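\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1.}\ }
\newcommand{\step}[1]{\medskip\noindent{\it Step} #1.\ }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Universal screening and the Morse index\\ of static Yang--Mills fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In Maxwell's theory the field of a static charge is proportional to the
charge. Mandula \cite{Ma} found in 1977 that a non-abelian theory
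behaves differently: the Coulomb field of a unit $SU(2)$ charge becomes
unstable when the coupling constant $g$ satisfies $g^2/4\pi>3/2$.
Sikivie and Weiss \cite{SW} constructed fields of lower energy, among
them a static magnetic dipole that screens the charge. Further
solutions and their stability were studied by Jackiw, Jacobs and Rebbi
\cite{JJR} and by Jackiw and Rossi \cite{JR}, and the instability has
reappeared in recent work on Wilson lines \cite{AC}. All of this
suggests that a strong color charge is screened by its own field. The
evidence, however, comes mostly from particular solutions and from
linearizations about them. This article proves that screening is a
property of every stable static field. At distance $d$ from the
sources, such a field is bounded by a function of $d$ alone, whatever
the strength, shape or number of the sources.

The starting point is a variational problem posed by Taubes \cite{T}.
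Give $su(2)$ the norm with $|\tau|^2=-2\,{\rm trace}(\tau\tau)$, and fix
orthonormal elements $\tau^1,\tau^2$. Let $r$ be the distance to the
origin in $\bR^3$, and let $\rho$ equal $3(4\pi)^{-1}\tau^1$ where
$r\leq1$ and zero elsewhere. The space $\ca$ consists of the $su(2)$
valued 1-forms $A$ that are locally of Sobolev class $L^2_1$, zero where
$r\leq 1$, smooth where $r>1$, and have square integrable magnetic
field $B_A=*F_A$. If $\Psi_A$ is the decaying solution of
$\na_A^*\na_A\Psi_A=\rho$, the energy of $A$ is
\[
\ce(A)=\tfrac12 g^{-2}\int|B_A|^2+\tfrac12 g^2\int|\na_A\Psi_A|^2 .\tag{1}
\]
Taubes showed that at large $g$ the least energy exceeds $g^2/40\pi$ by
an amount of order $g$. For a minimizer he obtained
$|\Psi_A|\leq cg^{-1/2}r^{-1}$ where $r\geq2$, but no pointwise control
of the fields. He described in detail instead the minimizer among the
1-forms $\alpha\sin\theta\,d\varphi\,\tau^2$, where $\alpha$ is a
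function and $\theta,\varphi$ are the spherical angles. This critical
point of $\ce$ is called {\it the dipole} below. He left open how a
true minimizer behaves, and suggested that the dipole might be one.

The main theorem here is local, and the sources do not appear in it.
Let $G$ be a compact semisimple Lie group, with an invariant inner
product on its Lie algebra $\mathfrak g$. Let $A$ be a smooth
$G$-connection over an open set $U\subset\bR^3$ and $\Phi$ a smooth
section of the adjoint bundle. Write $\na$, $\dv$ and $\curl$ for the
covariant operators defined by $A$, and set $E=\na\Phi$ and $B=*F_A$.
The pair $(A,\Phi)$ is a {\it static solution} when it obeys the first
two of the equations
\[
\dv E=0,\qquad \curl B=[\Phi,E],\qquad
\dv B=0,\qquad \curl E=[B,\Phi]. \tag{2}
\]
The last two are identities. A critical point of $\ce$ gives a static
solution where $r>1$, with $\Phi=g^2\Psi_A$.

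Static solutions are the critical points of $\frac12\int(|E|^2+|B|^2)$
among pairs $(A,E)$ that obey Gauss's law, with $\Phi$ as the Lagrange
multiplier. Write a first order change of $(A,E)$ as $(a,[a,\Phi]+v)$.
With repeated indices summed, the linearized Gauss law is
\[
\dv v+S(a)=0,\qquad\text{where}\quad S(a)=[\dv a,\Phi]+2[a_i,E_i], \tag{3}
\]
and the second variation of the energy is
\[
Q(a,v)=\int\Big(|\curl a|^2+\epsilon_{ijk}\ip{B_i}{[a_j,a_k]}
-|[a,\Phi]|^2+|v|^2\Big). \tag{4}
\]
A {\it variation} is a pair $(a,v)$ with compact support in $U$, with
$a$ smooth and $v$ square integrable, that obeys (3) in the sense of
distributions. The {\it index} of the solution on $U$ is the supremum
of the dimensions of the spaces of variations on which $Q$ is negative
definite. The solution is {\it stable} if its index is zero. Its size
is measured by
\[
m=|\Phi|+|E|^{1/2}+|B|^{1/2}, \tag{5}
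\]
which scales as an inverse length. Let $d$ denote the distance to the
complement of $U$.

\begin{theorem}
There is a constant $K$, depending only on $G$ and the inner product,
such that every static solution of finite index $N$ on an open set
$U\subset\bR^3$ satisfies
\begin{itemize}
\item $m\leq K(1+N)\,d^{-1}$ at every point of $U$;
\item $\int_{\{m>K/d\}}m^3\leq KN$.
\end{itemize}
In particular, a stable solution has $|\Phi|\leq Kd^{-1}$ and
$|E|+|B|\leq K^2d^{-2}$, and a solution of finite index on all of
$\bR^3$ has $\Phi=0$ and $B=0$.
\end{theorem}

No symmetry, boundary condition or energy bound is assumed. The theorem
fails for $G=U(1)$, where every solution is stable. The analogous
curvature bound also fails in four Euclidean dimensions, where
instantons of every size are stable.

Far from a bounded set of sources, the best constant for $\Phi$ can be
identified, and it is Mandula's. For $G=SU(n)$, let $\|\Phi\|$ be the
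operator norm of $\ad\Phi$. This is the largest difference of two
eigenvalues of $i\Phi$, and it equals $|\Phi|$ when $n=2$.

\begin{theorem}
Let $G=SU(n)$, and let $(A,\Phi)$ be a static solution of index at most
$N$ on the region $r>1$.
\begin{itemize}
\item Where $r\geq2$, one has $r\|\Phi\|\leq\frac32+\delta(r)$. Here
$\delta$ depends only on $n$ and $N$, and $\delta(r)\to0$ as
$r\to\infty$.
\item The field is asymptotically Coulombic and has no magnetic charge.
That is, there is $z\in[0,\frac32]$ such that, uniformly as $r\to\infty$,
\[
r\|\Phi\|\to z,\qquad r^2|E+r^{-1}\Phi\,dr|\to0,\qquad r^2|B|\to0 .
\]
\item If $z<\sqrt2$, then $|B|=O(r^{-2-\gamma})$ for every
$\gamma<(\frac94-z^2)^{1/2}-\frac12$.
\end{itemize}
Each $z\in[0,\frac32]$ occurs for some stable solution.
\end{theorem}

The exponent in the third point is the anomalous one that Taubes found
for the dipole. For the functional (1), these two theorems have the
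following consequences.

\begin{theorem}
There is a constant $c$ such that the following hold for all $g>0$.
\begin{itemize}
\item Where $r>1$, every local minimizer $A$ of $\ce$ satisfies
\[
g^2|\Psi_A|\leq c\,(r-1)^{-1},\qquad
|B_A|+g^2|\na_A\Psi_A|\leq c\,(r-1)^{-2}.
\]
\item Its effective charge $\lim_{r\to\infty}4\pi r|\Psi_A|$ exists and
is at most $6\pi g^{-2}$.
\item The Morse index of $\ce$ at the dipole is at least
$c^{-1}g^{3/4}-c$.
\end{itemize}
Thus, for all large $g$, the dipole does not minimize $\ce$, even
locally.
\end{theorem}

The magnetic field of the dipole at a fixed large radius grows with
$g$, whereas that of a true minimizer stays bounded. The energy that a
minimizer stores where $r\geq2$ is only $O(g^{-2})$. The constants come
from compactness arguments and are not explicit. In particular, it is
not decided here whether the dipole is a minimizer when $g^2$ is
slightly above $6\pi$.

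The case $\Phi=0$ is that of ordinary Yang--Mills connections in three
dimensions, and the proof applies on closed manifolds too.

\begin{theorem}
Let $M$ be a closed, oriented Riemannian $3$-manifold. There is a
constant $c=c(M,G)$ such that every Yang--Mills connection of Morse
index $N$ on a principal $G$-bundle over $M$ satisfies
\[
\int_M|F_A|^{3/2}\leq c\,(1+N)\qquad\text{and}\qquad
\sup_M|F_A|\leq c\,(1+N)^2 .
\]
Consequently, the gauge equivalence classes of Yang--Mills connections
of index at most $N$ on a given bundle form a compact set in the
$C^\infty$ topology.
\end{theorem}

The opposite inequality, $N\leq c\,(1+\int|F_A|^{3/2})$, is a bound of
Cwikel--Lieb--Rozenblum type; see \cite{GKS} for the four dimensional
version. So the index and the scale invariant curvature integral are
comparable, up to an additive constant.

Several earlier results bear on these theorems. Bourguignon and Lawson
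\cite{BL} classified stable Yang--Mills fields with small structure
group on $S^4$, using variations built from the curvature. Taubes
\cite{T2} bounded the index of non-minimal solutions there from below
by their topological charge. The closest result is that of Stern
\cite{St}. He used the variation $a=B$ to show that a minimizing
connection on a 3-manifold of non-negative Ricci curvature has parallel
curvature, assuming $F_A\in L^2\cap L^4$ if the manifold is not
compact. Deser \cite{D} excluded static solutions of finite energy on
$\bR^3$ by a virial identity. Nielsen and Olesen \cite{NO} showed that
a constant magnetic field is unstable, and Sikivie \cite{Si} showed the
same for abelian fields that are strong over a wide region.

The proof of Theorem 1 combines three of these ideas. Stern's variation
forces the magnetic field of a stable solution to be nearly constant,
and the Nielsen--Olesen mode forbids this unless the field is weak.
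Together they make the energy of a bounded entire solution grow more
slowly than the virial identity allows. The passage from such a
Liouville theorem to an a priori bound follows the pattern of \cite{BaL}
and \cite{PQS}. The linear dependence on $N$ comes from counting
disjoint unstable balls, a device used by Song \cite{So} for minimal
hypersurfaces. Here the virial identity enters a second time, to keep
the balls from accumulating at a single point.

Sections a--c contain preliminaries, and Sections d and e prove the
Liouville theorem. The counting is done in Sections f and g. Sections h
and i concern large $r$, and Section j assembles the four theorems.

\section*{a) Some properties of the second variation}

Theorems 1 and 4 are proved together. Accordingly, let $M$ be either
$\bR^3$ or a closed, oriented Riemannian 3-manifold, and let $U$ be
open in $M$. Formulas (2)--(5) are then read in an oriented orthonormal
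frame. Write $|x-y|$ for distance and $D(x,R)$ for an open ball. Set
$r_0=\infty$ if $M=\bR^3$, and let $r_0$ be half the injectivity radius
otherwise. From now on
$d(x)=\min\{r_0,{\rm dist}(x,M\setminus U)\}$. The letter $c$ denotes a
positive constant that may change from line to line. Unless stated
otherwise, it depends only on $M$, $G$ and the inner product.

Three elementary facts are used repeatedly. First, if all lengths are
multiplied by $\lambda$ and $\Phi$ is divided by $\lambda$, then a
solution remains a solution with the same index, and $m$ is divided by
$\lambda$.

Second, variations with disjoint supports are orthogonal for $Q$. Hence
a solution of index $N<\infty$ is unstable on at most $N$ members of
any family of disjoint open sets. It is also stable outside a compact
set, namely one that supports an $N$-dimensional negative subspace.

Third, integration by parts gives the Bochner formula
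\[
\int\big(|\curl a|^2+|\dv a|^2\big)
=\int\big(|\na a|^2+\epsilon_{ijk}\ip{B_i}{[a_j,a_k]}\big) \tag{6}
\]
for compactly supported 1-forms on $\bR^3$.

The following lemma connects $Q$ with the functional in (1).

\begin{lemma}
If $A$ is a critical point of $\ce$, then $(A,g^2\Psi_A)$ is a static
solution where $r>1$. Its index there is at most the Morse index of
$\ce$ at $A$. In particular, it is stable if $A$ is a local minimizer.
\end{lemma}

\pf{Lemma 5} Put $\Phi=g^2\Psi_A$, and let $a$ be smooth with compact
support where $r>1$. By Dirichlet's principle,
\[
g^2\ce(A+sa)=\tfrac12\int|B_{A+sa}|^2+\max_\eta\int
\Big(g^2\ip{\rho}{\Phi+\eta}-\tfrac12|\na_{A+sa}(\Phi+\eta)|^2\Big),
\]
where $\eta\in L^6$ and $\na\eta\in L^2$. Since
$\int\ip{E}{\na\eta}=g^2\int\ip{\rho}{\eta}$, the last integral equals
\begin{align*}
&\int\Big(\tfrac12|E|^2-s\ip{a}{[\Phi,E]}-\tfrac12s^2|[a,\Phi]|^2\Big)\\
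&\quad+\int\Big(s\ip{\eta}{S(a)}-s^2\ip{[a,\Phi]}{[a,\eta]}
-\tfrac12|\na\eta+s[a,\eta]|^2\Big).
\end{align*}
The Kato and Sobolev inequalities bound the $L^2$ norm of $[a,\eta]$ by
a multiple of that of $\na\eta$. So the maximum of the second line is
$\frac12s^2I(a)+O(s^3)$, where
\[
I(a)=\max_\eta\int\big(2\ip{\eta}{S(a)}-|\na\eta|^2\big). \tag{7}
\]
The term linear in $s$ gives $\curl B=[\Phi,E]$. The second derivative
of $g^2\ce(A+sa)$ at $s=0$ is (4) with $I(a)$ in place of $\int|v|^2$.
If $(a,v)$ obeys (3), then $\int\ip{\eta}{S(a)}=\int\ip{\na\eta}{v}$,
and so $I(a)\leq\int|v|^2$. Finally, $Q(0,v)\geq0$, so the map
$(a,v)\mapsto a$ is injective on any space where $Q$ is negative
definite. This proves the lemma.

\medskip
The particular form of $\rho$ played no role. The same proof applies to
any bounded source with compact support, on any source-free region
where $A$ may be varied.

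\section*{b) Limits of solutions}

Suppose that $m$ is bounded on a ball of unit size. On smaller balls
there are Coulomb gauges in which $A$ is bounded in $L^p_1$ for any
given $p<\infty$ (Uhlenbeck \cite{U}), and in these gauges (2) is an
elliptic system for $(A,\Phi)$. The usual bootstrap then bounds all
covariant derivatives of $\Phi$ and $B$ in the interior.

This gives a standard compactness statement. Take a sequence of
solutions on domains that exhaust $\bR^3$ or $\bR^3\setminus\{0\}$,
with $m$ uniformly bounded on compact sets. After gauge
transformations, a subsequence converges smoothly on compact sets to a
solution. The metrics may vary too, provided that they converge
smoothly to the Euclidean one, as happens when a closed manifold is
dilated by factors tending to infinity. All limits below are of this
kind.

A variation of the limit need not be a limit of variations, because the
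constraint (3) degenerates at reducible solutions. The loss is finite
dimensional, however.

\begin{lemma}
A limit of solutions of index at most $N$ has index at most $N+\dim G$.
\end{lemma}

\pf{Lemma 6} Let $k=\dim G$. Let $X$ be a finite dimensional normed
space of variations of the limit on which $Q$ is negative definite.
Choose a connected, smoothly bounded, relatively compact domain $V$
that contains their supports. A subscript $j$ refers to the $j$'th
solution. For $(a,v)\in X$ set
\[
w_j=\dv_jv+S_j(a)=(\dv_j-\dv)v+(S_j-S)(a).
\]
When $v$ is viewed as a vector field, $\dv_j-\dv$ has order zero. Hence
$w_j\to0$ in $L^2(V)$, uniformly on the unit sphere of $X$.

The kernel of the limiting Neumann Laplacian $\na^*\na$ on $V$ consists
of parallel sections, so its dimension is at most $k$. By the min-max
principle, the $(k+1)$'st Neumann eigenvalue of $\na_j^*\na_j$ exceeds
some fixed $\mu>0$ for all large $j$. Let $X_j\subset X$ be the
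subspace on which $w_j$ is orthogonal to the first $k$ eigensections.
For $(a,v)\in X_j$ there is a section $\eta_j$, linear in $(a,v)$, with
\[
\int_V\ip{\na_j\eta_j}{\na_j\xi}=\int_V\ip{w_j}{\xi}
\quad\text{for all }\xi\in L^2_1(V),\qquad
\int_V|\na_j\eta_j|^2\leq\mu^{-1}\int_V|w_j|^2 .
\]
Extend $\na_j\eta_j$ by zero outside $V$. Its divergence is then
$-w_j$, so $(a,v+\na_j\eta_j)$ is a variation of the $j$'th solution.
The value of $Q_j$ on it differs from $Q(a,v)$ by an amount that tends
to zero uniformly on the unit sphere of $X_j$. Therefore
$\dim X-k\leq\dim X_j\leq N$ for large $j$.

\medskip
The centers of the rescalings are chosen with the following familiar
lemma; compare \cite{PQS}.

\begin{lemma}
Let $L>0$, and suppose that $m(x)\geq\lambda>0$ and $2L/\lambda<d(x)$.
Then there is a point $y$ with $m(y)\geq\lambda$ such that
$D(y,L/m(y))$ lies in $D(x,2L/\lambda)$ and $m\leq2m(y)$ on
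$D(y,L/m(y))$.
\end{lemma}

\pf{Lemma 7} Start with $y_0=x$. If $m>2m(y_i)$ at some point of
$D(y_i,L/m(y_i))$, call that point $y_{i+1}$. Then
$m(y_i)\geq2^i\lambda$ and $|y_i-x|+L/m(y_i)<2L/\lambda$. The process
stops because $m$ is bounded on $D(x,2L/\lambda)$.

\section*{c) A lower bound for the energy}

This section shows that a solution cannot be concentrated near one
point. Stability is not needed. Fix $x\in U$, and for $R<d(x)$ write
$W(R)=\int_{D(x,R)}(|E|^2+|B|^2)$.

\begin{lemma}
Every static solution has the following properties.
\begin{itemize}
\item $W(s)/s\leq c\,W(R)/R$ whenever $s\leq R<d(x)$.
\item If $m(x)>0$, $2/m(x)\leq R<d(x)$ and $m\leq4m(x)$ on $D(x,R)$,
then $\int_{D(x,R)}m^4\geq c^{-1}R\,m(x)^2$.
\end{itemize}
\end{lemma}

\pf{Lemma 8} Let $u=\frac12(|E|^2+|B|^2)$, and introduce the stress
tensor
\[
T_{ij}=u\,\delta_{ij}-\ip{E_i}{E_j}-\ip{B_i}{B_j}. \tag{8}
\]
By (2),
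\begin{align*}
\na_iT_{ij}&=\epsilon_{jik}\big(\ip{E_i}{(\curl E)_k}
+\ip{B_i}{(\curl B)_k}\big)\\
&=\epsilon_{jik}\ip{\Phi}{[E_i,B_k]+[E_k,B_i]}=0 .
\end{align*}
Moreover, the trace of $T$ is $u$, and $T(\nu,\nu)\leq u$ for unit
vectors $\nu$. Contract $T$ with the gradient of
$\frac12|x-(\cdot)|^2$ and apply the divergence theorem on $D(x,R)$. The
result is $W\leq RW'$ on $\bR^3$, and $(1-cR^2)W\leq RW'$ on a closed
manifold. Integration gives the first point.

For the second, rescale so that $m(x)=1$. One of the three terms in (5)
is then at least $1/3$ at $x$. Suppose that it is $|\Phi|$. Since
\[
\Delta|\Phi|^2=2|E|^2\geq0, \tag{9}
\]
the mean value inequality gives $\int_{D(x,R)}|\Phi|^4\geq c^{-1}R^3$,
which suffices because $R\geq2$. In the other two cases, the derivative
bounds of Section b give $W(1)\geq c^{-1}$, and then the first point
gives $W(R)\geq c^{-1}R$.

\section*{d) The instability of nearly constant fields}

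In this section and the next, $M=\bR^3$. The first lemma is where the
semisimplicity of $G$ is used. Its unstable mode is that of \cite{NO}.

\begin{lemma}
A solution on $\bR^3$ with $\na\Phi=0$, $\na B=0$ and $m\neq0$ has
infinite index.
\end{lemma}

\pf{Lemma 9} The curvature annihilates parallel sections, so
$\Phi,B_1,B_2,B_3$ commute with one another. In the radial gauge they
are constants in a maximal abelian subalgebra, and
$A=\frac12F_{ij}x_i\,dx_j$. The solution is translation invariant up to
gauge, so it is enough to find one variation with $Q<0$.

Since $\mathfrak g$ has no center, there is a root plane on which these
four elements do not all act as zero. Identify the plane with $\bC$.
After a rotation of $\bR^3$, the elements $\Phi,B_1,B_2,B_3$ act on it
as $i\mu,0,0,ib$, where $b\geq0$ and $b+\mu^2>0$. If $a$ takes values
in this plane, has compact support and obeys $\dv a=0$, then $(a,0)$ is
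a variation, and
\[
Q(a,0)=\int\big(|\curl a|^2+2b\ip{ia_1}{a_2}-\mu^2|a|^2\big). \tag{10}
\]
When $b=0$, a large dilate of any non-zero $a$ of this kind makes (10)
negative.

When $b>0$, the derivatives on the root plane are
$\na_1=\partial_1-\frac{ib}{2}x_2$, $\na_2=\partial_2+\frac{ib}2x_1$
and $\na_3=\partial_3$. The 1-form
\[
\omega=e^{-b(x_1^2+x_2^2)/4}\,(dx_1-i\,dx_2)
\]
has zero curl and zero divergence, and
$2\ip{i\omega_1}{\omega_2}=-|\omega|^2$. For $a=\chi(x_3)\,\omega$, the
integral in (10) is therefore
\[
\int_{\bR^2}|\omega|^2\cdot\int_\bR\big(\chi'^2-(b+\mu^2)\chi^2\big),
\]
and this is negative for a suitable $\chi$ with compact support.

It remains to make the support of $\omega$ compact. Multiply $\omega$
by a standard cutoff function of $(x_1,x_2)/R$, let $h$ be the
divergence of the product, and add
$(ib)^{-1}(\na_1h\,dx_2-\na_2h\,dx_1)$. The added term has divergence
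$-h$ because $[\na_1,\na_2]=ib$. The sum is thus divergence free. As
$R\to\infty$, it converges to $\omega$ in $L^2(\bR^2)$ together with
its covariant derivative, so (10) is still negative for large $R$.

\medskip
A quantitative version follows by compactness.

\begin{proposition}
There is a constant $L_0$ with the following property. If a solution
with $\Phi=0$ is stable on $D(x,L_0/\lambda)$ and
$|B(x)|\geq\lambda^2$, then
\[
\int_{D(x,L_0/\lambda)}|\na B|^2\geq\lambda^3/L_0 .
\]
\end{proposition}

\pf{Proposition 10} Otherwise there is a counterexample with $L_0=j$
for each positive integer $j$. Apply Lemma 7 with $L=j/3$, move the
resulting point $y$ to the origin, and rescale so that $m(y)=1$. This
gives a stable solution on $D(0,j/3)$ with $m\leq2$, $|B(0)|=1$ and
$\int|\na B|^2\leq1/j$. A limit has $\Phi=0$, $\na B=0$ and $|B(0)|=1$.
Its index is finite by Lemma 6, contrary to Lemma 9.

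\section*{e) Bounded solutions on $\bR^3$}

The a priori estimates rest on the following Liouville theorem.

\begin{proposition}
A static solution on $\bR^3$ with finite index and bounded $m$ has
$m=0$.
\end{proposition}

\pf{Proposition 11} There are three steps. In them, constants may
depend on the solution.

\step{1} Suppose that a solution has $E=0$. Then (2) gives $\curl B=0$,
$\dv B=0$ and $[B,\Phi]=0$. Let $\zeta$ be a smooth function with
compact support in a region where the solution is stable, and put
$a=\zeta B$. Then $S(a)=0$ and $[a,\Phi]=0$, so $(a,0)$ is a variation.
Also $|\curl a|^2+|\dv a|^2=|d\zeta|^2|B|^2$. Using (6) to replace the
cubic term in (4) gives
\[
0\leq Q(a,0)\leq2\int|d\zeta|^2|B|^2-\int|\na(\zeta B)|^2 .
\]
Since $(1+\sqrt2)^2<6$, it follows that
\[
\int\zeta^2|\na B|^2\leq6\int|d\zeta|^2|B|^2 . \tag{11}
\]

\step{2} This step shows that $\Phi=0$. If not, translate the solution
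along a sequence of points where $|\Phi|$ tends to its supremum, and
take a limit. For the limit, $|\Phi|$ attains a positive maximum. By
(9) and the strong maximum principle, $|\Phi|$ is constant and $E=0$.

The limit has finite index by Lemma 6, so it is stable outside a
compact set. Given a large $R$, choose a ball of radius $2R$ in the
stable region. As $B$ is bounded, (11) shows that the integral of
$|\na B|^2$ over the concentric ball of radius $R$ is at most $cR$.
That ball contains at least $c^{-1}R^{3/2}$ disjoint balls of radius
$R^{1/2}$, and on one of them the integral is at most $cR^{-1/2}$. Move
its center to the origin and let $R\to\infty$. This second limit has
$\na\Phi=0$, $\na B=0$, $\Phi\neq0$ and finite index, which Lemma 9
forbids.

\step{3} Now $\Phi=0$. Let $W(R)=\int_{r<R}|B|^2$, and take $R$ so
large that the solution is stable where $r>R/8$. By (11),
\[
J(R):=\int_{R/2\leq r\leq4R}|\na B|^2\leq cR^{-2}W(8R). \tag{12}
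\]
For $\lambda\geq2L_0/R$, let $\Omega_\lambda$ be the part of the shell
$R\leq r\leq2R$ where $|B|\geq\lambda^2$. Choose a maximal set of
points in $\Omega_\lambda$ at mutual distance at least $2L_0/\lambda$.
The balls of radius $L_0/\lambda$ about them are disjoint and lie in
the domain of the integral in (12). By Proposition 10, there are at
most $L_0\lambda^{-3}J(R)$ of them. The balls of twice the radius cover
$\Omega_\lambda$, so its volume is at most $c\lambda^{-6}J(R)$.
Integrating against $4\lambda^3d\lambda$ gives
\[
\int_{R\leq r\leq2R}|B|^2\leq c\,\big(\lambda_0^4R^3+\lambda_0^{-2}J(R)\big)
\]
for any $\lambda_0\geq2L_0/R$. The choice
$\lambda_0=\max\{2L_0/R,(J(R)/R^3)^{1/6}\}$ and (12) yield
\[
\int_{R\leq r\leq2R}|B|^2\leq c\,\big(R^{-1}+R^{-1/3}W(8R)^{2/3}\big). \tag{13}
\]

Suppose that $W(R)=O(R^p)$ with $p>1/2$. Summing (13) over dyadic
shells then gives $W(R)=O(R^{(2p-1)/3})$. Since $B$ is bounded, $p=3$
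is allowed. Hence so is $p=5/3$, and hence so is $p=7/9$. Thus
$W(R)/R\to0$, and the first point of Lemma 8 forces $B=0$.

\section*{f) A family of unstable balls}

Return now to a general $M$. Proposition 11 has the following local
consequence.

\begin{proposition}
There is a constant $L\geq1$ with the following property. If $m(y)>0$,
$L/m(y)\leq d(y)$ and $m\leq2m(y)$ on $D(y,L/m(y))$, then the solution
is unstable on this ball.
\end{proposition}

\pf{Proposition 12} Otherwise, take stable counterexamples with
$L\to\infty$ and rescale them so that $m(y)=1$. If $M$ is closed, the
dilation factors are at least $L/r_0$, so the metrics converge to the
Euclidean one. A limit is a solution on $\bR^3$ with $m\leq2$ and
$m(0)=1$. It has finite index by Lemma 6, contrary to Proposition 11.

\medskip
For this section and the next, fix a solution of finite index $N$ on
$U$. Call $y$ a {\it peak} if $m(y)>0$, $3L/m(y)\leq d(y)$ and
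$m\leq2m(y)$ on $D(y,3L/m(y))$. The solution is then unstable on the
smaller ball $D_y=D(y,L/m(y))$. So at most $N$ of these balls can be
pairwise disjoint. Let $Y$ be a maximal set of peaks with pairwise
disjoint $D_y$. It has at most $N$ elements and may be empty. These
finitely many points control $m$ away from the boundary.

\begin{lemma}
If $m(x)>9L/d(x)$, then there is $y\in Y$ with
\[
m(x)\leq2m(y)\qquad\text{and}\qquad m(x)\,|x-y|\leq9L .
\]
\end{lemma}

\pf{Lemma 13} Lemma 7, with $3L$ in place of $L$, gives a peak $y'$
with $m(y')\geq m(x)$ and $|x-y'|\leq6L/m(x)$. By maximality, $D_{y'}$
meets $D_y$ for some $y\in Y$. If $m(y')>m(y)$, then $|y-y'|<2L/m(y)$,
and so $m(y')\leq2m(y)$ because $y$ is a peak. Thus $m(y')\leq2m(y)$ in
all cases. It follows that $|y-y'|\leq3L/m(y')\leq3L/m(x)$, and both
inequalities result.

\section*{g) Counting the unstable balls}

Lemma 13 does not bound the height of a peak. Such a bound follows from
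Lemma 8, which implies that a high peak must be accompanied by many
others.

\begin{proposition}
There is a constant $K$, depending only on $M$, $G$ and the inner
product, such that $m\leq K(1+N)/d$ on $U$ and
$\int_{\{m>K/d\}}m^3\leq KN$.
\end{proposition}

\pf{Proposition 14} The argument has three steps.

\step{1} There is a constant $K_1\geq4$ such that if $R<d(p)$,
$R\,m(p)\geq K_1$ and $m\leq4m(p)$ on $D(p,R)$, then
\[
\#\big(Y\cap D(p,R)\big)\geq R\,m(p)/K_1 . \tag{14}
\]
To see this, let $n$ denote the left hand side, and take
$x\in D(p,R/2)$. Then $d(x)\geq R/2$. Either $m(x)\leq18L/R$, or Lemma
13 supplies $y\in Y$ with $|x-y|\leq9L/m(x)<R/2$. In the latter case
$y\in D(p,R)$ and
\[
m(x)\leq\min\{4m(p),\,9L/|x-y|\}.
\]
The fourth power of the right hand side has integral at most $c\,m(p)$
in $x$. Together with the second point of Lemma 8, this gives
\[
c^{-1}R\,m(p)^2\leq\int_{D(p,R/2)}m^4\leq cR^{-1}+c\,n\,m(p).
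\]
When $R\,m(p)$ is large, the term $cR^{-1}$ can be absorbed on the
left, and (14) follows.

\step{2} Now take any $x$ and $R$ with $R<d(x)$ and $R\,m(x)\geq2K_1$.
Let $p$ maximize $(R-|p-x|)^2m(p)$ over $D(x,R)$, and put
$R'=\frac12(R-|p-x|)$. Then $m\leq4m(p)$ on $D(p,R')$, and
\[
4R'^2m(p)\geq R^2m(x). \tag{15}
\]
As $2R'\leq R$, this implies $R'm(p)\geq\frac12R\,m(x)\geq K_1$. So
(14) applies to $D(p,R')$, and gives $N\geq R\,m(x)/(2K_1)$. Hence
$R\,m(x)\leq2K_1\max\{1,N\}$ for all $R<d(x)$. This is the pointwise
bound.

Each of the points counted in $D(p,R')$ has $m(y)\leq4m(p)$. Therefore
(14) and (15) also give
\[
\sum_{y\in Y\cap D(x,R)}m(y)^{-1/2}\;\geq\;\frac{R'm(p)^{1/2}}{2K_1}
\;\geq\;\frac{R\,m(x)^{1/2}}{4K_1}. \tag{16}
\]

\step{3} Suppose that $m(x)>2K_1/d(x)$, and use (16) with
$R=2K_1/m(x)$. The result is
\[
m(x)^3\leq2\sum_{y\in Y\cap D(x,R)}m(y)^{-1/2}\,m(x)^{7/2}.
\]
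Each $y$ in this sum has $m(x)|x-y|\leq2K_1$. It also has
$m(x)\leq c\,m(y)$. Indeed, if $|x-y|<3L/m(y)$, then $m(x)\leq2m(y)$
because $y$ is a peak; and otherwise $3L/m(y)\leq2K_1/m(x)$.
Consequently
\[
m(x)^3\leq c\sum_{y\in Y}m(y)^{-1/2}
\min\{m(y),\,|x-y|^{-1}\}^{7/2}. \tag{17}
\]
In three dimensions, the integral in $x$ of
$\min\{\lambda,|x-y|^{-1}\}^{7/2}$ is at most $c\lambda^{1/2}$. So each
term of (17) has integral at most $c$. There are at most $N$ terms, and
this gives the integral bound.

\section*{h) The behavior of the fields at large $r$}

In this section $G=SU(n)$, and constants may depend on $n$ and $N$.

\begin{proposition}
A static solution of index at most $N$ on the region $r>1$ has the
three properties listed in Theorem $2$.
\end{proposition}

\pf{Proposition 15} The proof takes four steps.

\step{1} Put $t=\ln r$ and use the product metric on $\bR\times S^2$. A
prime denotes the covariant derivative in $t$, and a subscript $S$
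marks the covariant operators on $S^2$. In an oriented orthonormal
frame on $S^2$, write $\star(\omega_1,\omega_2)=(-\omega_2,\omega_1)$.
Define $\phi,q,\sigma,b,\beta$ by
\[
\phi=r\Phi,\qquad q=\phi'-\phi,\qquad\sigma=\na_S\phi,\qquad
F_A=dt\wedge\beta+b\,{\rm vol}_{S^2}.
\]
Then $r^4|E|^2=|q|^2+|\sigma|^2$ and $r^4|B|^2=|b|^2+|\beta|^2$. The
equations in (2) become
\[
\begin{aligned}
\sigma'-\sigma+[\phi,\beta]&=\na_Sq,&\quad
\dv_S\sigma&=-q',&\quad \curl_S\sigma&=[b,\phi],\\
\beta'-\beta+[\phi,\sigma]&=-\star\na_Sb,&
\dv_S\beta&=[\phi,q],& \curl_S\beta&=b'.
\end{aligned} \tag{18}
\]
Proposition 14 gives $m\leq c/r$ where $r\geq2$. By Section b, all five
quantities are then uniformly bounded for $t\geq1$, as is each of their
covariant derivatives.

Pair the first equation on each line of (18) with $\sigma$ and $\beta$
respectively, add, and integrate by parts on $S^2$. The brackets
cancel, leaving
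\[
\frac{d}{dt}\int_{S^2}\big(|\sigma|^2+|\beta|^2-|q|^2-|b|^2\big)
=2\int_{S^2}\big(|\sigma|^2+|\beta|^2\big).
\]
The integral on the left is bounded, and so
\[
\int_1^\infty\!\!\int_{S^2}\big(|\sigma|^2+|\beta|^2\big)\leq c. \tag{19}
\]

The Bochner formula on the sphere will also be needed. It reads
\[
\int_{S^2}\big(|\dv_S\omega|^2+|\curl_S\omega|^2\big)
=\int_{S^2}\big(|\na_S\omega|^2+|\omega|^2
+2\ip{b}{[\omega_1,\omega_2]}\big). \tag{20}
\]
Since $2|\na_S\omega|^2\geq|\dv_S\omega|^2+|\curl_S\omega|^2$, it
implies
\[
\int_{S^2}\big(|\dv_S\omega|^2+|\curl_S\omega|^2\big)
\geq\int_{S^2}\big(2|\omega|^2+4\ip{b}{[\omega_1,\omega_2]}\big). \tag{21}
\]

\step{2} This step identifies the possible limits at infinity. It uses
Mandula's mode and the known instability of non-abelian magnetic
monopoles \cite{BN}.

\begin{lemma}
Suppose that a solution on $\bR^3\setminus\{0\}$ has finite index,
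bounded $\phi$ and $\sigma=\beta=0$. Then $b=0$, $\phi$ is parallel,
and $\|\phi\|\leq3/2$.
\end{lemma}

\pf{Lemma 16} Choose a gauge in which $A$ has no $dt$ component. Then
$A$ is independent of $t$. By (18), so are $q$ and $b$, and
$\na_Sb=0$. The only bounded solution of $\phi'=\phi+q$ is $\phi=-q$.
Thus $\phi$ is parallel and the solution is invariant under dilations.
It must be stable, since the dilates of one negative variation would
make the index infinite.

Let $\omega$ be a non-zero, Lie algebra valued 1-form on $S^2$ with
$\dv_S\omega=0$, and let $a=w(t)\,\omega$, where $w$ has compact
support. As $E$ is radial, $S(a)=0$, and
\[
Q(a,0)=\int_{\bR\times S^2}e^{-t}\Big(w'^2|\omega|^2+w^2\big(
|\curl_S\omega|^2+2\ip{b}{[\omega_1,\omega_2]}-|[\omega,\phi]|^2\big)\Big).
\]
The infimum of $\int e^{-t}w'^2/\int e^{-t}w^2$ is $1/4$, by Hardy's
inequality. Stability therefore requires
\[
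\int_{S^2}\Big(\tfrac14|\omega|^2+|\curl_S\omega|^2
+2\ip{b}{[\omega_1,\omega_2]}-|[\omega,\phi]|^2\Big)\geq0. \tag{22}
\]

Suppose that $b\neq0$. Since $b$ is parallel and $S^2$ is simply
connected, the holonomy lies in a torus. The associated $\bC^n$ bundle
then splits into parallel line bundles of constant curvature. Their
degrees sum to zero and do not all vanish, so two of them differ by at
least 2. Hence the adjoint bundle has a parallel summand that is a
complex line bundle of degree at least 2. The canonical bundle of $S^2$
has degree $-2$, so there is a non-zero holomorphic 1-form $\omega$
with values in this summand. It has $\dv_S\omega=\curl_S\omega=0$, and
(20) gives $2\int\ip{b}{[\omega_1,\omega_2]}\leq-\int|\omega|^2$. This
contradicts (22).

So $b=0$, and there is a gauge with $A=0$ and $\phi$ constant. Take
$\omega=(\star d\cos\theta)\,\xi$, where $\xi$ is a unit vector with
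$|[\xi,\phi]|=\|\phi\|$. Then $\int|\curl_S\omega|^2=2\int|\omega|^2$,
and (22) reads $\|\phi\|^2\leq9/4$.

\step{3} The function $\|\Phi\|$ is subharmonic. Indeed, given a point
$x$, choose $\xi$ in the unit ball of the dual norm with
$\ip{\xi}{\Phi(x)}=\|\Phi(x)\|$, and extend $\xi$ by parallel transport
along the lines through $x$. The smooth function $\ip{\xi}{\Phi}$
touches $\|\Phi\|$ from below at $x$, and its Laplacian there is
$\ip{\xi}{\dv E}=0$. Since $\Phi\to0$ at infinity, comparison with
multiples of $1/r$ shows that $z(r)=\max_{|x|=r}\|\phi\|$ is
non-increasing. Let $z$ be its limit.

If the first point of Theorem 2 failed, there would be $\varepsilon>0$
and solutions of index at most $N$ with $z(r)\geq\frac32+\varepsilon$
for $1\leq t\leq t_j$, where $t_j\to\infty$. By (19), the interval
$[1,t_j]$ contains a subinterval of length $t_j^{1/2}$ over which
$|\sigma|^2+|\beta|^2$ has integral at most $c\,t_j^{-1/2}$. Dilate so
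that its midpoint is $t=0$, and take a limit. The limit has finite
index by Lemma 6, so Lemma 16 applies to it. But it has
$\max\|\phi\|\geq\frac32+\varepsilon$, a contradiction.

For the second point, translate a single solution along any sequence
$t_j\to\infty$. By (19) and Lemma 6, Lemma 16 applies to every limit.
So $b$, $\beta$, $\sigma$ and $\phi'$ vanish on the limit, and
$\|\phi\|$ is constant there, necessarily equal to $z$. Since
$r^4|E+r^{-1}\Phi\,dr|^2=|\phi'|^2+|\sigma|^2$, the second point
follows.

\step{4} The decay rate comes from a second order equation for
$\omega=\beta+\sigma$, a Yang--Mills analogue of Teukolsky's equation
\cite{Te}. Write $Pf=f'-[\phi,f]$. Adding the two lines of (18) gives
\[
\omega'-\omega+[\phi,\omega]=\na_Sq-\star\na_Sb,\qquad
Pq=-\dv_S\omega,\qquad Pb=\curl_S\omega .
\]
Also $P\na_Sf-\na_SPf=[\omega,f]$. Applying $P$ to the first equation
therefore gives
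\begin{multline*}
\omega''-\omega'+[\phi'+\phi,\omega]-[\phi,[\phi,\omega]]\\
=-\na_S\dv_S\omega-\star\na_S\curl_S\omega+[\omega,q]-[\star\omega,b].
\end{multline*}
Pair this with $\omega$ and integrate over the sphere to obtain
\[
\int_{S^2}\ip{\omega}{\omega''-\omega'}=\int_{S^2}\Big(|\dv_S\omega|^2
+|\curl_S\omega|^2+2\ip{b}{[\omega_1,\omega_2]}-|[\phi,\omega]|^2\Big).
\tag{23}
\]

Suppose that $z<\sqrt2$ and $0<\gamma<(\frac94-z^2)^{1/2}-\frac12$, so
that $\gamma^2+\gamma<2-z^2$. Let $s(t)$ be the norm of $\omega$ in
$L^2(S^2)$. Since $b\to0$ and $\|\phi\|\to z$, (21) and (23) show that
there is $t_0$ such that
\[
s''-s'\geq(\gamma^2+\gamma)\,s\qquad\text{wherever $t\geq t_0$ and $s>0$.}
\]
As $s$ is bounded, the maximum principle gives
$s\leq s(t_0)e^{-\gamma(t-t_0)}+\varepsilon e^{(1+\gamma)t}$ for every
$\varepsilon>0$. Thus $s=O(e^{-\gamma t})$. Replacing $\Phi$ by $-\Phi$
gives the same bound for $\beta-\sigma$, and hence for $\beta$.

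All higher derivatives of $\beta$ are bounded, and $\gamma$ ranges over
an open interval. So interpolation gives
$|\beta|+|\na_S\beta|=O(e^{-\gamma t})$ pointwise for each such
$\gamma$. Finally, $b'=\curl_S\beta$ and $b\to0$, so $b$ obeys the same
bound. This proves the third point.

\section*{i) The Coulomb solution}

The constant $3/2$ cannot be lowered. The next lemma is essentially
Mandula's \cite{Ma}; a proof is included for the present definition of
stability.

\begin{lemma}
If $\tau\in su(n)$ and $\|\tau\|\leq3/2$, then the solution $A=0$,
$\Phi=\tau/r$ is stable on $\bR^3\setminus\{0\}$.
\end{lemma}

\pf{Lemma 17} Let $(a,v)$ be a variation and put $w=[a,\tau]$, so that
$S(a)=r\dv(r^{-2}w)$. As in the proof of Lemma 5,
$\int|v|^2\geq\int(2\ip{\eta}{S(a)}-|\na\eta|^2)$ for all smooth $\eta$
with compact support in $\bR^3\setminus\{0\}$. Write $\eta=-\chi/r$.
Since $1/r$ is harmonic, $\int|\na\eta|^2=\int r^{-2}|d\chi|^2$, and
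hence
\[
Q(a,v)\geq\int|da|^2-\inf_\chi\int r^{-2}|w-d\chi|^2 . \tag{24}
\]
Both integrals are squared $L^2$ norms on $\bR\times S^2$ with the
weight $e^{-t}$. In this Hilbert space, let $u=u_0\,dt+u_S$ be the
component of $w$ orthogonal to all $d\chi$. The infimum in (24) is
$\int e^{-t}|u|^2$. Also $du=dw$ and $u_0'-u_0+\dv_Su_S=0$, so $u$ is
smooth. The mean of $u_0$ over $S^2$ is a multiple of $e^t$, and
integrability forces it to vanish. Integration by parts, justified by
cutting off in $t$, now gives
\begin{align*}
\int e^{-t}|dw|^2&=\int e^{-t}\big(|u'|^2+|\na_Su_0|^2
+|\dv_Su_S|^2+|\curl_Su_S|^2\big)\\
&\geq\big(\tfrac14+2\big)\int e^{-t}|u|^2 .
\end{align*}
The last step uses Hardy's inequality, the Poincar\'e inequality on
$S^2$, and (21) with $b=0$. Since $|dw|\leq\frac32|da|$, the right hand
side of (24) is non-negative.

\section*{j) The proofs of Theorems 1--4}

It remains to collect the preceding results and to apply them to the
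charged ball.

\pf{Theorem 1} This is Proposition 14 with $M=\bR^3$. For a solution on
all of $\bR^3$, apply the pointwise bound on balls whose radii tend to
infinity.

\pf{Theorem 2} The three listed properties are Proposition 15, and the
last sentence follows from Lemma 17.

\pf{Theorem 3} By Lemma 5, a local minimizer gives a stable solution
$(A,g^2\Psi_A)$ on the region $r>1$, where $d=r-1$. The first point is
then Theorem 1. By Theorem 2, $4\pi r|\Psi_A|$ tends to $4\pi zg^{-2}$
with $z\leq3/2$, and this is the second point.

The third point uses two facts from \cite{T}. The dipole is a critical
point of $\ce$ on all of $\ca$. Moreover, by Theorem 2 there, there is
a constant $c_0\geq2$ such that, for all large $g$,
\[
|\alpha|\geq c_0^{-1}g^{1/2}r^{-1}\sin\theta\qquad\text{where }r\geq c_0.
\]
By Stokes' theorem, the magnetic flux through the upper hemisphere of
radius $r$ has size $2\pi|\alpha(r,\pi/2)|$. Hence the integral of
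$|B|$ over the shell $c_0\leq r\leq2c_0$ is at least $c^{-1}g^{1/2}$.
By H\"older's inequality, the integral of $m^3\geq|B|^{3/2}$ over this
shell is at least $c^{-1}g^{3/4}$. Since $d\geq1$ on the shell, the
part where $m\leq K/d$ contributes at most a constant. The second point
of Theorem 1 now shows that the index on $r>1$ is at least
$c^{-1}g^{3/4}-c$, and Lemma 5 transfers this bound to $\ce$. Enlarging
$c$ covers the remaining values of $g$.

\pf{Theorem 4} Take $U=M$ and $\Phi=0$. Then $(a,0)$ is a variation for
every $a$, and $Q(a,v)\geq Q(a,0)$. So the index is the usual Morse
index of the Yang--Mills functional. Here $d=r_0$ and $m=|F_A|^{1/2}$,
and Proposition 14 gives
\[
\sup_M m\leq K(1+N)/r_0,\qquad
\int_M m^3\leq KN+(K/r_0)^3\,{\rm vol}(M).
\]
By Uhlenbeck's theorem \cite{U} and elliptic regularity, a sequence of
Yang--Mills connections with uniformly bounded curvature has a
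subsequence that converges smoothly after gauge transformations. A
finite dimensional space on which the Hessian of the limit is negative
definite has the same property far along the subsequence. So the limit
also has index at most $N$.

\end{document}
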